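\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mreg}{\mathcal{M}_{\mathrm{reg}}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{\textbf{Recurrence and ergodicity for Lorentz tubes\\
without randomness or algebraicity,\\ in every dimension}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the billiard in an unbounded region of $\R^d$, $d\ge2$, that lies
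in a cylinder and is bounded by flat and dispersing walls. Under uniform
geometric bounds and a finite-horizon condition, we prove that \emph{every} such
Lorentz tube is recurrent, and ergodic if it is connected. This was known for
almost every tube in a stationary ensemble and, for $d\ge3$, only with algebraic
walls. The main step is a proof of local ergodicity by way of sets of finite
perimeter. It also gives the ergodicity of finite-horizon Sinai billiards with
arbitrary $C^3$ dispersing scatterers, in any dimension.
\end{abstract}

\section{Introduction}

A Lorentz tube (LT) is a billiard in $\R^d$ whose table is unbounded in one
direction and bounded in the others. One may picture an endless pipe crowded
with fixed convex obstacles. A point particle moves at unit speed and is
reflected specularly by the obstacles and by the pipe. The invariant measure is
infinite, so Poincar\'e's theorem does not apply. The first question is therefore
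whether the particle keeps coming back, or a positive measure of trajectories
escapes.

The known answers concern typical tubes, or tubes with a special structure.
Cristadoro, Lenci and Seri \cite{cls} drew the cells of a planar LT from a
stationary ergodic process and proved almost sure recurrence. Seri, Lenci, Degli
Esposti and Cristadoro \cite{sldc} did the same for $d\ge3$, assuming that the
walls are pieces of algebraic varieties. Lenci and Troubetzkoy \cite{lt} treated
planar tubes, possibly with infinite horizon, that contain arbitrarily long
repetitions of one cell. None of these results applies to an arbitrary
prescribed sequence of cells. Canestrari and Lenci \cite{cl}, who recently derived
K-mixing from recurrence in the plane, describe the recurrence of aperiodic
billiards as largely open.

The algebraicity assumption comes from the theory of compact billiards. The
proof in \cite{sldc} needs the local ergodic theorem of Sinai and Chernov
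\cite{sc}. B\'alint, Chernov, Sz\'asz and T\'oth \cite{bcst1} found that for
$d\ge3$ the iterated singularity sets are less regular than had been supposed,
and they repaired that theorem for algebraic scatterers; see also the survey
\cite{sz}. Smooth scatterers were approached through the structure of the
singularity sets in the preprint \cite{ba}. Bachurin, B\'alint and T\'oth
\cite{bbt} proved ergodicity for them under a growth property. That property
follows from a bound on the complexity of the singularities, which has not been
verified in any example \cite{nt}.

\medskip

Here we remove both restrictions. We show that every LT with uniform geometry
and finite horizon is recurrent, and that the flux crossing a stretch of length
$n$ tends to zero uniformly over all such tubes. To our knowledge this is new
even for $d=2$. The walls need only be piecewise $C^3$. We also obtain the
ergodicity of connected LTs, and of finite-horizon Sinai billiards on the
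$d$-torus, with no assumption of algebraicity, genericity or complexity.

There are two steps. The first replaces the local ergodic theorem. The points
whose stable or unstable fronts have size less than $\delta$ have measure
$O(\delta)$, an estimate that goes back to \cite{sc}. We observe that this gives
invariant sets a \emph{finite perimeter}, by a criterion in the spirit of
\cite{bbm}. (Invariant sets of bounded variation are familiar for piecewise
expanding maps.) By De Giorgi's theorem, the boundary of such a set has a normal
almost everywhere. The flow stretches this normal exponentially, which forces the
perimeter to vanish. The growth of the normal to a \emph{smooth} invariant
hypersurface was studied by Chernov and Sim\'anyi \cite{cs}, and Sim\'anyi used it
for hard balls \cite{si}. In our argument the hypersurface is supplied by
geometric measure theory, so we never describe the iterated singularity sets.

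The second step passes from almost every tube to every tube. If a tube were
transient, a positive flux would run along it. Averaging the translates of the
tube, in the manner of Krylov and Bogolyubov, we would get a stationary ensemble
with ballistic trajectories. This is excluded by the first step, through the
`point of view of the particle' of \cite{le,cls,sldc}. A flux estimate also
underlies the proof of recurrence in \cite{lt}.

Section \ref{sec-res} states the results. Section \ref{sec-flow} deduces them
from two technical statements, which are proved in Section \ref{sec-det}. The
appendix compares our hypotheses with those of \cite{sldc} and gives examples.

\section{Mathematical formulation of the results}
\label{sec-res}

Fix $d\ge2$ and $K\ge3$. A \emph{table} is an open set $Q\subset\R^d$ together
with a closed set $E\subset\R^d\setminus Q$, whose points are called
\emph{edges}. Put
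\[
 s(q):=\dist(q,\R^d\setminus Q),\qquad \rho(q):=\min\{1,\dist(q,E)\},
\]
and let $\mB(a,r)$ denote an open ball. Our first two assumptions are:

\begin{itemize}
\item[(H1)] For every $q\in Q$ there is a $C^2$ function $f$ on
$\mB(q,\rho(q)/K)$ such that
\[
 f(q)>0,\qquad \{f>0\}\subset Q,\qquad \{f=0\}\cap Q=\emptyset .
\]
The quantities $|f|$, $|\nabla f|$, $\|D^2f\|$ and the Lipschitz constant of
$D^2f$ are at most $K$, and $|\nabla f|\ge1/K$. Either $f$ is affine, or
$D^2f\ge1/K$ throughout the ball.

\item[(H2)] $\Leb\{y\in\mB(a,1):\rho(y)<r\}\le Kr^2$ for all $a\in\R^d$ and
$0<r\le1$.
\end{itemize}

We call $\{f=0\}$ a \emph{wall}; it may be empty. It is \emph{flat} if $f$ is
affine and \emph{curved} otherwise. The second fundamental form of a curved wall
lies between $K^{-2}$ and $K^2$. Thus (H1) says that the particle sees at most one
wall at the scale of its distance from the edges. Nothing is required behind that
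wall, so infinitely thin flat partitions are allowed. (H2) says that the edges
have codimension two, uniformly.

The phase space is $\mM:=Q\times S^{d-1}$, with the product metric and the
Liouville measure $dm=dq\,dv$. The particle moves straight until it reaches a
point $p\notin Q$. If $p\notin E$, then (H1), applied just before the hit, places
$p$ on a wall. If the hit is transversal, the particle is reflected, and we write
$\varphi\in[0,\pi/2)$ for the angle of incidence. A hit at an edge or a tangential
hit is \emph{singular} and ends the trajectory. A segment of trajectory is
\emph{regular} if it has finitely many collisions, none singular. The last
assumption is (A4) of \cite{sldc}:

\begin{itemize}
\item[(H3)] On a regular segment, every open time interval of length $1$ contains
at most $K$ collisions. Every closed time interval of length $K$ contains a
collision with a curved wall at which $\cos\varphi\ge1/K$.
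\end{itemize}

A table satisfying (H1)--(H3) is \emph{admissible}. An \emph{admissible LT} is an
admissible table with $Q\subset\R\times\{y\in\R^{d-1}:|y|<K\}$.

Let $\phi^t$ be the billiard flow, which preserves $m$, and let $q_t(x)$ be the
position at time $t$. Let $\xi$ be the first coordinate of the position, and put
$\xi_t(x):=\xi(q_t(x))$. The set $\mreg$ of points whose trajectory is regular on
all bounded time intervals has full measure, by \eqref{good} below.

\begin{theorem}\label{thm-main}
Every admissible LT is Poincar\'e recurrent. That is, for every measurable
$A\subset\mM$, almost every point of $A$ returns to $A$ at arbitrarily large
times.
\end{theorem}

\begin{remark}
The main theorem of \cite{sldc} gives this conclusion for almost every
realization of a random LT, under assumptions called (A1)--(A6). Here there is no
probability law (A1), no algebraicity in (A2), and no passage condition (A5).
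Assumption (A6), on the neighborhoods of all the singularity manifolds in phase
space, is replaced by (H2), which concerns the edges alone. The appendix derives
(H1) from (A3), (A4) and the smoothness in (A2).
\end{remark}

Theorem \ref{thm-main} has a uniform companion. Equip the set
$\{(q,v)\in\mM:\xi(q)=a,\ v_1>0\}$ with the flux measure $d\mu=v_1\,dq\,dv$. Let
$\Phi(a,n)$ be the measure of those of its points whose trajectory reaches
$\xi=a+n$ before it returns to $\xi=a$.

\begin{theorem}\label{thm-flux}
For fixed $d$ and $K$, $\Phi(a,n)\to0$ as $n\to\infty$, uniformly in $a$ and in
the admissible LT.
\end{theorem}

\begin{theorem}\label{thm-erg}
If an admissible table is connected and recurrent, then $(\mM,\phi^t,m)$ is
ergodic. In particular, every connected admissible LT is ergodic.
\end{theorem}

\begin{theorem}\label{thm-sinai}
Consider a periodic, locally finite family of pairwise disjoint compact convex
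bodies in $\R^d$, $d\ge2$, whose boundaries are $C^3$ and have positive definite
second fundamental form. Assume that every line meets the interior of one of
them. Then the billiard flow on the quotient torus is ergodic, and hence so is
the collision map.
\end{theorem}

We obtain no rate in Theorem \ref{thm-flux}. We do not address K-mixing for
non-algebraic walls, or the recurrence of gases that are unbounded in two
directions.

\section{Flow of the proofs}
\label{sec-flow}

Call $x,y\in\mreg$ \emph{forward asymptotic} if $|q_t(x)-q_t(y)|\to0$
exponentially fast as $t\to+\infty$. Define \emph{backward asymptotic} in the same
way. The following statement takes the place of the local ergodic theorem. It
holds for all admissible tables, whether or not they are tubes or recurrent.

\begin{theorem}\label{thm-rig}
Let $u^+,u^-:\mreg\to\R$ be measurable and constant along trajectories. Assume
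that $u^+$ takes equal values at forward asymptotic points, that $u^-$ takes equal
values at backward asymptotic points, and that $u^+=u^-$ almost everywhere. Then
$u^+$ is a.e.\ constant on $Q'\times S^{d-1}$, for each connected component $Q'$
of $Q$.
\end{theorem}

Let $\mX$ be the set of all admissible LTs with the given $d$ and $K$, allowing
$Q=\emptyset$. We give it the metrizable topology of locally uniform convergence
of $(s,\rho)$, and we denote its elements simply by $Q$. Let $\sigma:\mX\to\mX$ be
the translation by $-\mathbf e_1$, and set
\[
 \Delta_T(Q):=\int_{\{0\le\xi<1\}}|\xi_T-\xi|\,dm .
\]

\begin{proposition}\label{prop-cpt}
The space $\mX$ is compact and every $\Delta_T$ is continuous. The map
$(Q,x)\mapsto q_t(x)$ is continuous at each pair whose trajectory is regular up to
time $t$.
\end{proposition}

Both statements are proved in Section \ref{sec-det}. Together they rule out
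ballistic motion.

\begin{proposition}\label{prop-ball}
Let $Q_n\in\mX$, and let $I_n$ be intervals with integer endpoints and
$|I_n|\to\infty$. There is a subsequence along which, for all $T\in\Z^+$,
\[
 \frac1{|I_n|}\int_{\{\xi\in I_n\}}|\xi_T-\xi|\,dm\longrightarrow\beta(T),
\]
where the integral refers to $Q_n$. Moreover $\beta(T)/T\to0$ as $T\to\infty$.
\end{proposition}

\begin{proof}
Let $\Pi_n$ be the average of the Dirac masses at $\sigma^jQ_n$, over the $j$ with
$(j,j+1)\subset I_n$. The left-hand side equals $\int\Delta_T\,d\Pi_n$. By
Proposition \ref{prop-cpt}, a subsequence of $\Pi_n$ converges to a
$\sigma$-invariant probability $\Pi$, and $\beta(T)=\int\Delta_T\,d\Pi$.

We now take the point of view of the particle. Give the set of pairs $(Q,x)$ with
$0\le\xi(x)<1$ the finite measure $\Pi(dQ)\,m(dx)$. Define almost everywhere
\[
 \mathcal F(Q,x):=(\sigma^kQ,\ \phi^1x-k\mathbf e_1),\qquad
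 k:=\lfloor\xi_1(x)\rfloor .
\]
This map is invertible. It preserves the measure, because $\phi^1$ preserves $m$
and $\sigma$ preserves $\Pi$. The Birkhoff sums of $\xi_1-\xi$ are $\xi_T-\xi$.
Put
\[
 u^\pm(x):=\limsup_{t\to\pm\infty}\frac{\xi_t(x)}t .
\]
By Birkhoff's theorem for $\mathcal F$ and $\mathcal F^{-1}$, for $\Pi$-a.e.\ table
these are limits and they agree a.e.\ in $\{0\le\xi<1\}$. By the invariance of
$\Pi$, the same holds a.e.\ in $\mM$.

Theorem \ref{thm-rig} now shows that $u^+(q,-v)=u^+(q,v)$ a.e. On the other hand,
time reversal gives $u^+(q,-v)=-u^-(q,v)=-u^+(q,v)$ a.e. Hence $u^+=0$ a.e. Since
$|\xi_T-\xi|\le T$, dominated convergence gives $\beta(T)/T\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
It is enough to show that $\phi^1$ has no wandering set of positive measure. Let
$A\subset\{|\xi|<R\}$ be such that the sets $\phi^jA$, $j\in\Z$, are disjoint.
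Bounded parts of the tube have finite measure. So, by Borel--Cantelli,
$|\xi_j(x)|\to\infty$ for a.e.\ $x\in A$.

Let $\psi_n:=\max\{0,\min\{1,2-|\xi|/n\}\}$, with $T\in\Z^+$ and $n\ge R+T$. For
a.e.\ $x\in A$ and each $j=0,\dots,T-1$, the sequence $\psi_n(\phi^{j+kT}x)$,
$k\ge0$, starts at $1$ and is eventually $0$. Therefore
\[
 T\le\sum_{i\ge0}\bigl|\psi_n(\phi^{i+T}x)-\psi_n(\phi^ix)\bigr| .
\]
We integrate over $A$ and use the disjointness of its images:
\[
 T\,m(A)\le\int_\mM|\psi_n\circ\phi^T-\psi_n|\,dm
 \le\frac1n\int_{\{|\xi|\le3n\}}|\xi_T-\xi|\,dm .
\]
Proposition \ref{prop-ball} gives $m(A)\le6\beta(T)/T$ for all $T$. Thus
$m(A)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-flux}]
By translation and monotonicity we may take $a=0$ and $n$ an integer. Let $T<n$.
A trajectory counted in $\Phi(0,n)$ crosses the slab $0<\xi<n$ in a time
$t_*\ge n$, and
\[
 \int_0^{t_*-T}(\xi_{t+T}-\xi_t)\,dt
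 =\int_{t_*-T}^{t_*}\xi_t\,dt-\int_0^T\xi_t\,dt\ge T(n-T).
\]
Distinct crossings are disjoint in phase space, and $dm=d\mu\,dt$ on their union.
Hence
\[
 T(n-T)\,\Phi(0,n)\le\int_{\{0\le\xi\le n\}}|\xi_T-\xi|\,dm .
\]
Suppose that $\Phi(0,n)\ge\eps>0$ along a sequence of tubes, with $n\to\infty$.
Then Proposition \ref{prop-ball} gives $\eps\le\beta(T)/T$ for all $T$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-erg}]
Let $g\in C^1_c(\mM)$ and $g_0(q,v):=e^{-|q|}$. By recurrence,
$\int_0^Tg_0\circ\phi^t\,dt$ diverges a.e.\ as $T\to\pm\infty$. Hopf's ratio
ergodic theorem \cite{ho} says that
\[
 \int_0^Tg\circ\phi^t\,dt\Big/\int_0^Tg_0\circ\phi^t\,dt
\]
converges a.e., in both directions of time, to the conditional expectation of
$g/g_0$ given the invariant sets, relative to the finite measure $g_0m$. Let
$u^\pm$ be the upper limit of this ratio as $T\to\pm\infty$ where the denominator
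diverges, and $0$ elsewhere.

Let $x,y$ be forward asymptotic. The support of $g$ is at a positive distance from
the walls. So, if $t$ is large and one of $\phi^tx$, $\phi^ty$ lies in that
support, both particles fly freely for a fixed time. Their velocities are then
exponentially close as well. Consequently the numerators for $x$ and $y$ differ by
a bounded amount, and so do the denominators. This gives $u^+(x)=u^+(y)$, and the
same argument works for $u^-$.

By Theorem \ref{thm-rig} the conditional expectation is constant. The functions
$g/g_0$ are dense in $L^1(g_0m)$, so the flow is ergodic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-sinai}]
The complement $Q$ of the bodies in $\R^d$ is connected. We check that it is
admissible, with $E=\emptyset$ and $K$ large. Near a body, (H1) holds with
$f=e^{\tilde s}-1$, where $\tilde s$ is the signed distance from its boundary.
The collision rate is bounded, because the bodies are convex and uniformly
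separated.

If the second half of (H3) failed for every $K$, there would be segments of
duration $n\to\infty$ whose collisions all have $\cos\varphi<1/n$. Each such
collision changes the velocity by at most $2/n$. After lattice translations, a
subsequence would converge to a line that avoids the interiors of all the bodies.
This is excluded by assumption.

Now argue as in the previous proof. Use for $u^\pm$ the upper Birkhoff averages of
a $C^1_c$ function on the phase space of the torus billiard, lifted to $\mM$.
\end{proof}

\section{The detailed arguments}
\label{sec-det}

We fix an admissible table. The positive constants $c,C,\lambda$ depend only on
$d$ and $K$, and $c,C$ may change from line to line. The constants
$c_\eps,C_\eps,C_\delta$ may also depend on their subscript. We write
$\mM(a,R):=\{(q,v)\in\mM:|q-a|<R\}$.

Let $\mM^t$ be the open set of points whose trajectory is regular up to time $t$
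and has no collision at time $t$. The map $\phi^t:\mM^t\to\mM^{-t}$ is a
volume-preserving $C^1$ diffeomorphism with locally Lipschitz derivative.

\subsection{Passing near a singularity}

Let $\Lambda:=\{q\in Q:s(q)<\rho(q)/2K\}$. Near $q\in\Lambda$, the function $s$ is
the distance from the convex set $\{f\le0\}$, with $f$ as in (H1). So $s$ is $C^2$
on $\Lambda$, the vector $N:=\nabla s$ has unit length, and $0\le D^2s\le K^2$.
Put $v_N:=|v\cdot N(q)|$. At a collision, both one-sided limits of $v_N$ equal
$\cos\varphi$. As long as $s<\rho/2K$ along a trajectory, collisions included, we
have the following:
\begin{equation}\label{conv}
 t\mapsto s(q_t)\ \text{is convex},\qquad
 \Bigl|\frac{d}{dt}s(q_t)\Bigr|=v_N,\qquad
 v_N\ \text{is $K^2$-Lipschitz in }t .
\end{equation}

We claim that, for $0<r\le\eta\le1$,
\begin{equation}\label{vol1}
 \Leb\{q\in\mB(a,2):0<s(q)\le r,\ \eta/4\le\rho(q)\le2\eta\}\le Cr\eta .
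\end{equation}
If $r\ge\eta/100K$, this follows from (H2). Otherwise, move the set along the
vector field $N$ for the times $kr\le\eta/40K$, $k=0,1,\dots$ The set stays in
$\Lambda$, its volume does not decrease because $\operatorname{div}N\ge0$, and $s$
increases by $kr$. We get at least $c\eta/r$ disjoint images inside
$\mB(a,3)\cap\{\rho\le3\eta\}$. The latter set has volume at most $C\eta^2$, which
proves \eqref{vol1}. Summing over dyadic $\eta$, and using (H2) where $\rho\le r$,
we get
\begin{equation}\label{vol2}
 \Leb\{q\in\mB(a,2):0<s(q)\le r\}\le Cr .
\end{equation}

Set
\[
 W(r,\rho):=\max\{\sqrt r,\ r/\rho\},\qquad
 \tau(r,\rho):=\frac r{10K^2W(r,\rho)}=\frac{\min\{\sqrt r,\rho\}}{10K^2}.
\]
We call $(q,v)\in\mM$ \emph{$r$-critical} in either of these two cases:
\begin{itemize}
\item[(i)] $\rho(q)\le40Kr$;
\item[(ii)] $\rho(q)>40Kr$, $s(q)\le r$ and $v_N\le W(r,\rho(q))$.
\end{itemize}
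An $r$-critical point is $r'$-critical for all $r'\ge r$. Just before a singular
hit, a trajectory is $r$-critical, whatever the value of $r>0$. If a trajectory is
not $r$-critical at times arbitrarily close to a collision, then
$\cos\varphi\ge\sqrt r$ at that collision.

Suppose that case (ii) occurs at time $t$, and write $\rho=\rho(q_t)$. By
\eqref{conv}, at all times $t'\in[t-\tau(r,\rho),t]$ we have
\begin{equation}\label{stay}
 0.9\rho\le\rho(q_{t'})\le1.1\rho,\qquad s(q_{t'})\le2r,\qquad
 v_N\le2W(r,\rho).
\end{equation}
Indeed, these bounds keep $s<\rho/2K$ along the trajectory. While that is so,
$v_N$ changes by at most $K^2\tau\le W/10$, and $s$ by at most $2W\tau\le r$.

\begin{lemma}\label{lem-crit}
\emph{(a)} The set of $x\in\mM(a,1)$ such that $\phi^tx$ is $r$-critical for some
$t\in[0,1]$ has measure at most $Cr$.

\emph{(b)} Let the trajectories of $x$ and $x'$ be regular on $[0,t]$, with
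positions at most $r$ apart during $I:=[t-1,t]\cap[0,t]$, and let
$s(q_0(x'))>2r$. If $\phi^tx'$ is $r$-critical, then $\phi^{t'}x$ is
$C_0r$-critical for some $t'\in I$, where $C_0:=(90K^2)^2$.
\end{lemma}

\begin{proof}
(a) We may assume $r<1$. In case (i), at the last multiple of $r$ not exceeding
$t$, the point lies in $\{\rho\le41Kr\}\cap\mM(a,2)$. This set has measure at most
$Cr^2$, and there are at most $C/r$ such times. The contribution is at most $Cr$.

In case (ii), let $\eta=2^{-j}$ be such that $\eta/2<\rho(q_t)\le\eta$. Consider
the last multiple of $\tau(r,\eta)/2$ not exceeding $t$. By \eqref{stay}, the point
then lies in
\[
 \{s\le2r,\ \eta/4\le\rho\le2\eta,\ v_N\le4W(r,\eta)\}\cap\mM(a,2).
\]
By \eqref{vol1}, this set has measure at most $Cr\eta W(r,\eta)$. The contribution
of $\eta$ is thus at most
\[
 \frac{Cr\eta W(r,\eta)}{\tau(r,\eta)}\le C\max\{r\eta,\ r^2/\eta\}.
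\]
The sum over dyadic $\eta\in[r,1]$ is at most $Cr$.

(b) In case (i), $\rho(q_t(x))\le41Kr$ and we are done. In case (ii), put
$\rho=\rho(q_t(x'))$ and $\tau=\tau(r,\rho)$. By \eqref{stay} and the assumption on
$q_0(x')$, the interval $[t-\tau,t]$ is contained in $I$. On it, the trajectory of
$x$ satisfies $s\le3r$, and its value of $\rho(\cdot)$ lies in $[\rho/2,2\rho]$. So
\eqref{conv} applies to $x$. A convex function with values in $[0,3r]$ has slope at
most $9r/\tau$, in absolute value, on the middle third of the interval. There
$v_N\le90K^2W(r,\rho)\le W(C_0r,2\rho)$, so the point is $C_0r$-critical.
\end{proof}

For $0<\delta<1$, let $\mG_\delta$ be the set of $x\in\mM$ such that $\phi^tx$ is
not $\delta(1+|t|)^{-d-2}$-critical at any time $t\in\R$ at which it is defined.
Then $\mG_\delta\subset\mreg$. At time $\pm k$, the points of $\mM(a,2)$ lie over
a union of at most $C(1+k)^d$ unit balls. So Lemma \ref{lem-crit}(a), the
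invariance of $m$ and time reversal give
\begin{equation}\label{good}
 m\bigl(\mM(a,2)\setminus\mG_\delta\bigr)
 \le C\sum_{k\ge0}(1+k)^d\,\delta\,(1+k)^{-d-2}\le C\delta .
\end{equation}

\subsection{Jacobi fields and fronts}

We recall the standard form of the linearized flow \cite{sc,bcst2}. The tangent
space at $(q,v)$ is the direct sum of the line spanned by $X=(v,0)$ and of
$v^\perp\times v^\perp$. The flow preserves $X$ and this splitting. We denote the
vectors in the second summand by $(J,J')$ and call their evolution a \emph{Jacobi
field}. A flight of duration $t$ sends $(J,J')$ to $(J+tJ',J')$. A collision sends
it to
\[
 (RJ,\ RJ'+\Theta RJ),\qquad \Theta=2\cos\varphi\;V^*\mathbf k\,V .
\]
Here $R$ is the reflection, $\mathbf k$ is the second fundamental form, and $V$
projects $(v^+)^\perp$ onto the tangent hyperplane of the wall along the outgoing
velocity $v^+$. The symplectic form $J_1\cdot J_2'-J_1'\cdot J_2$ is preserved. We
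have $0\le\Theta\le2K^2/\cos\varphi$, and $\Theta\ge2K^{-3}$ at the collisions
provided by (H3).

It follows that $J\cdot J'$ is non-decreasing in time and that $|J|$ is convex.
Assume that $J\cdot J'\ge0$ at time $t_0$. Then $|J|$ is non-decreasing from $t_0$
on. For $t\ge t_0$, some collision in $[t+1,t+K+1]$ raises the slope of $|J|$ by at
least $2K^{-3}|J(t)|$. Hence
\begin{equation}\label{grow}
 |J(t+K+2)|\ge(1+2K^{-3})\,|J(t)|\qquad(t\ge t_0).
\end{equation}

Let $T\ge1$ and $x\in\mM^T$. We need two families of Jacobi fields along the
trajectory of $x$.

\medskip\noindent
\emph{Fields with $J(T)=0$.} By convexity and the time reverse of \eqref{grow},
\begin{equation}\label{contr}
 (T-t)|J'(T)|\le|J(t)|\le Ce^{-\lambda t}|J(0)|\qquad(0\le t\le T).
\end{equation}
These fields form a Lagrangian subspace. So $J'(t)=-B(t)J(t)$ for $t<T$, with
$B(t)$ symmetric. We have
\begin{equation}\label{blow}
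 B(t)\ge c .
\end{equation}
Indeed, the slope of $|J|$ at $t$ is at most that of its chord over
$[t,\min\{t+K+2,T\}]$, which is at most $-c|J(t)|$. Put $B_T(x):=B(0)$. If there is
no collision in $[0,\eps]$, where $\eps\le1$, then $B_T(x)\le1/\eps$. This is
because $J(t)=(I-tB_T(x))J(0)$ cannot vanish for $t<\eps$ unless $J(0)=0$.

\medskip\noindent
\emph{Fields with $J'(0)=0$.} For these, $|J|$ is non-decreasing, and
$J'(t)=U(t)J(t)$ with $U(t)\ge0$ symmetric. A flight does not increase $\|U\|$.
Therefore
\begin{equation}\label{ubd}
 \|U(t)\|\le\sum_{t_i\le t}\|\Theta_i\|,
\end{equation}
where the $t_i$ are the collision times. The linear map $J(0)\mapsto J(T)$ is
invertible, and the modulus of its determinant is
\[
 D_T(x):=|\det\partial_qq_T(x)|>0 .
\]

By the implicit function theorem, the level sets of $q_T$ in $\mM^T$ are locally
graphs over the velocity. They satisfy
\begin{equation}\label{ode}
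 dq=-B_T(q,v)^{-1}\,dv ,
\end{equation}
an equation with locally Lipschitz coefficients. These level sets are our
finite-time substitutes for stable manifolds.

\begin{lemma}\label{lem-front}
There is $c_1=c_1(d,K)>0$ with the following property. Let $T\ge1$ and
$x=(q,v)\in\mG_\delta\cap\mM^T$, with $s(q)\ge\delta$. Solving \eqref{ode} from $x$
along the great circles through $v$ defines a $C^1$ map $h$ on the cap
$\{w\in S^{d-1}:\dist(w,v)<c_1\delta\}$. The points $x_w:=(h(w),w)$ lie in $\mM^T$
and satisfy $q_T(x_w)=q_T(x)$ and $Dh(w)=-B_T(x_w)^{-1}$. Moreover,
\begin{align}
 |q_t(x_w)-q_t(x)|&\le Ce^{-\lambda t}\dist(w,v)\qquad(0\le t\le T),
 \label{close}\\
 |\log D_T(x_w)-\log D_T(x)|&\le C_\delta .\label{dist}
\end{align}
No constant depends on $T$.
\end{lemma}

\begin{proof}
Let $x(\ell)$ be the maximal solution in $\mM^T$ over a great circle through $v$,
where $\ell<c_1\delta$ is the arc length. Its derivative is a Jacobi field with
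$J(T)=0$ and $|J'(0)|=1$. By \eqref{blow}, $|J(0)|\le C$. Integrating \eqref{contr}
in $\ell$, we get \eqref{close} as long as the solution exists. (This holds first
for a.e.\ $t$, by Fubini, and then for all $t$ by continuity.)

Put $r_t:=\delta(1+t)^{-d-2}/C_0$. If $c_1$ is small, then \eqref{close} shows that
$s(q_0(x(\ell)))>2r_t$, and that the trajectories of $x(\ell)$ and $x$ are at most
$r_t$ apart during $[t-1,t]\cap[0,t]$. Since $x\in\mG_\delta$, Lemma
\ref{lem-crit}(b) gives:
\begin{equation}\label{notcrit}
 \phi^tx(\ell)\ \text{is not $r_t$-critical, for any }t\in[0,T].
\end{equation}

Suppose that the solution stops at some $\ell_*<c_1\delta$. It is Lipschitz, so it
has a limit $x_*$, which lies in $\mM$. Until its first singular hit, the
trajectory of $x_*$ is the limit of those of $x(\ell)$. So it satisfies
\eqref{close}, and therefore \eqref{notcrit}. Hence it has no singular hit in
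$[0,T]$. Also $q_T(x_*)=q_T(x)\in Q$. Thus $x_*\in\mM^T$ and the solution can be
continued, a contradiction. So $h$ is defined and continuous on the whole cap. It
is $C^1$, with the stated derivative, by the implicit function theorem.

It remains to prove \eqref{dist}. By \eqref{notcrit}, the collisions of $x(\ell)$
satisfy $\cos\varphi_i\ge\sqrt{r_{t_i}}$. By (H3) and \eqref{ubd}, the quantities
$1/\cos\varphi_i$, $\|\Theta_i\|$ and $\|U(t)\|$ are then bounded by $C_\delta$
times a fixed power of $1+t_i$, respectively $1+t$. By \eqref{contr},
\[
 |J'(t)|\le|J'(T)|+\sum_{t_i>t}\|\Theta_i\|\,|J(t_i)|
 \le C_\delta e^{-\lambda t/2}.
\]
The $\ell$-derivative of the velocity on a flight is $J'$. The $\ell$-derivatives
of the time and the position of the $i$-th collision are at most
$2|J(t_i)|/\cos\varphi_i$.

On each flight, choose an orthonormal basis of the hyperplane orthogonal to the
velocity, parallel with respect to $\ell$. The derivatives of its vectors have norm
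at most $|J'|$. In these bases, the evolution of Jacobi fields over $[0,T]$ is a
product $M=M_k\cdots M_1$ of flight matrices and collision matrices. Each factor
is locally Lipschitz in $\ell$. By (H1), $R$ and $\Theta$ are locally Lipschitz
functions of the collision point and the velocity, with constants polynomial in
$1/\cos\varphi$. So, if the factor $M_j$ ends at time $t$, then for a.e.\ $\ell$
\begin{equation}\label{dm}
 \|(\partial_\ell M_j)M_j^{-1}\|\le C_\delta e^{-\lambda t/3}.
\end{equation}

Let $\iota(J):=(J,0)$ and $\pi(J,J'):=J$, so that $D_T=|\det(\pi M\iota)|$.
Differentiating, we find
\[
 \partial_\ell\log D_T=\sum_j\tr\bigl[(\partial_\ell M_j)M_j^{-1}A_j\bigr],
\]
where
\[
 A_j:=M_j\cdots M_1\,\iota\,(\pi M\iota)^{-1}\,\pi\,M_k\cdots M_{j+1}.
\]
We have $A_j^2=A_j$. The range of $A_j$ is the graph of $U$ and its kernel is the
graph of $-B$, both taken just after the $j$-th factor. Thus $A_j(J,J')=(Y,UY)$,
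where
\[
 Y=J+(U+B)^{-1}(J'-UJ).
\]
(For $j=k$, simply $Y=J$.) Since $U\ge0$ and $B\ge c$, we get
$\|A_j\|\le C(1+\|U\|)^2$. This grows polynomially in time, and the number of
factors per unit time is bounded. By \eqref{dm},
$|\partial_\ell\log D_T|\le C_\delta$, which proves \eqref{dist}.
\end{proof}

By time reversal, the level sets of $q_{-T}$ have the same properties. They satisfy
$dq=+B_{-T}^{-1}\,dv$, where $B_{-T}(q,v):=B_T(q,-v)$. We put
$D_{-T}(q,v):=D_T(q,-v)$.

\subsection{The Hopf argument at scale $\delta$}

Let $u^\pm$ be as in Theorem \ref{thm-rig}. For $0<\eps\le1$ define
\[
 \mM_\eps:=\{(q,v)\in\mM:q+tv\in Q\text{ for }|t|\le\eps\}.
\]
These sets are open and their union is $\mM$. Below, $|x-y|$ is the Euclidean
distance in $\R^d\times\R^d$.

\begin{lemma}\label{lem-hopf}
For every $\eps$ there is $c_\eps>0$ with the following property. If
$F\subset\mM_\eps$ is compact and $\delta$ is small enough, depending on $F$, then
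$u^+(x)=u^-(y)$ for a.e.\ pair $(x,y)\in\mG_\delta\times\mG_\delta$ with $x\in F$
and $|x-y|<c_\eps\delta$.
\end{lemma}

\begin{proof}
All the points considered in this proof lie within $C\delta$ of $F$. We take
$\delta$ so small that they belong to a fixed compact subset of $\mM_\eps$, on
which $s\ge\delta$. We discard the null set of points that have a collision at an
integer time. Fix $T\in\Z^+$ and a pair $x=(q_x,v_x)$, $y=(q_y,v_y)$ as in the
statement.

\medskip\noindent
\emph{Step 1: the two fronts meet, up to a time shift.} Let $h^+$ be the map of
Lemma \ref{lem-front} for $x$, and let $h^-$ be its backward analogue for $y$. Then
\[
 Dh^\pm=\mp B_{\pm T}^{-1},\qquad \eps\le B_{\pm T}^{-1}\le C .
\]
If $c_\eps$ is small, $H:=h^+-h^-$ is defined on the closed cap of radius
$c_1\delta/2$ about $v_x$. There $|H|\le C\delta$, and $|H(v_x)|\le C|x-y|$.

Let $\psi(w):=H(w)\cdot w$. The range of $DH(w)$ is orthogonal to $w$. So, along a
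great circle of unit speed,
\[
 \dot\psi=H\cdot\dot w,\qquad
 \ddot\psi=-(B_T^{-1}+B_{-T}^{-1})\dot w\cdot\dot w-\psi
 \le-2\eps+C\delta\le-\eps .
\]
If $c_\eps$ is a small enough multiple of $\eps$, it follows that $\psi<\psi(v_x)$
on the boundary of the cap. So $\psi$ has an interior maximum $w$. At that point
$H(w)=\theta_Tw$, with $|\theta_T|\le C\delta<\eps$. Put $z_T:=(h^+(w),w)$. Then
$\phi^{-\theta_T}z_T=(h^-(w),w)$.

\medskip\noindent
\emph{Step 2: the point $z_T$ seldom lies in a small set.} Let $S^+_wz$ be the
point obtained by solving \eqref{ode} from $z$ along the shortest arc from the
velocity of $z$ to $w$, whenever the solution exists. It is defined on an open set
of pairs $(z,w)$. It is $C^1$ there, since it is locally determined by
$q_T(S_w^+z)=q_T(z)$. Define $S^-_w$ in the same way, using $q_{-T}$. For $z=(q,v)$
put
\[
 \Psi(z,\theta,w,w'):=(S^+_wz,\ S^-_{w'}z'),\qquad z':=(q-\theta v,v).
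\]
This is a $C^1$ map between manifolds of dimension $4d-2$. By uniqueness for
\eqref{ode}, we have $(x,y)=\Psi(z_T,\theta_T,v_x,v_y)$.

We compute the Jacobian of $\Psi$ at this point. The variables $w,w'$ are
coordinates on both sides, so we may hold them fixed. Differentiating
$q_T(x)=q_T(z)$ and $q_{-T}(y)=q_{-T}(z')$ gives
\begin{align*}
 \partial_qq_T(x)\,dq_x&=\partial_qq_T(z)\,\bigl(dq+B_T(z)^{-1}dv\bigr),\\
 \partial_qq_{-T}(y)\,dq_y&=\partial_qq_{-T}(z')\,
 \bigl(dq-v\,d\theta-\theta\,dv-B_{-T}(z')^{-1}dv\bigr).
\end{align*}
The Jacobian is therefore
\[
 \frac{D_T(z)}{D_T(x)}\;\frac{D_{-T}(z')}{D_{-T}(y)}\;
 \bigl|\det\bigl(B_T(z)^{-1}+B_{-T}(z')^{-1}+\theta I\bigr)\bigr|\le C_\delta ,
\]
by \eqref{dist} and \eqref{blow}.

Let $Z\subset\mM$ be open. The pairs $(x,y)$ with $z_T\in Z$ are contained in
\[
 Y_T:=\Psi\bigl(\{z\in Z,\ |\theta|\le1,\ \operatorname{Jac}\Psi\le C_\delta\}\bigr).
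\]
By the area formula, $(m\times m)(Y_T)\le C_\delta\,m(Z)$, uniformly in $T$.

\medskip\noindent
\emph{Step 3: passing to the limit.} Choose $Z$ of arbitrarily small measure,
containing the complement of $\mreg$ and the set $\{u^+\ne u^-\}$. By Fatou's
lemma, $\liminf_TY_T$ has measure at most $C_\delta\,m(Z)$. For a pair $(x,y)$
outside this set, $z_T\notin Z$ for infinitely many $T$. Along a subsequence,
$z_T\to z\notin Z$ and $\theta_T\to\theta$.

The point $z$ belongs to $\mreg$, so we may pass to the limit in \eqref{close} for
each fixed $t$. Hence $z$ is forward asymptotic to $x$. Likewise $\phi^{-\theta}z$
is backward asymptotic to $y$. We conclude that
\[
 u^+(x)=u^+(z)=u^-(z)=u^-(\phi^{-\theta}z)=u^-(y).
\]
Letting $m(Z)\to0$ finishes the proof.
\end{proof}

\subsection{The perimeter is finite}

Fix $b\in\R$ and let $\chi$ be the indicator function of $\{u^+>b\}$. To prove
Theorem \ref{thm-rig}, it suffices to show that the distributional differential
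$D\chi$ vanishes, for every $b$.

\begin{lemma}\label{lem-bv}
The function $\chi$ has locally bounded variation in $\mM$. Its perimeter measure
$P:=|D\chi|$ satisfies $P(\mM_\eps\cap\mM(a,1))\le C_\eps$ for all $a\in\R^d$.
\end{lemma}

\begin{proof}
Let $F\subset\mM_\eps\cap\mM(a,1)$ be compact, let $\delta$ be small, and put
$r:=c_\eps\delta$. By Lemma \ref{lem-hopf}, for a.e.\ pair with $x\in F$,
$|x-y|<r$ and $\chi(x)\ne\chi(y)$, one of the two points lies outside
$\mG_\delta$. So \eqref{good} gives
\[
 \int_F\int_{|x-y|<r}|\chi(x)-\chi(y)|\,dm(y)\,dm(x)\le C\delta\,r^{2d-1}.
\]
Let $k_r(x,y)$ be a standard mollifier on $\R^d\times S^{d-1}$. It is a function of
$|x-y|$, supported in $|x-y|<r$, with integral $1$ in $y$ and
$|\nabla_xk_r|\le Cr^{-2d}$. The function
$\chi_r(x):=\int k_r(x,y)\chi(y)\,dm(y)$ satisfies
\[
 \nabla\chi_r(x)=\int\nabla_xk_r(x,y)\,\bigl(\chi(y)-\chi(x)\bigr)\,dm(y).
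\]
Hence $\int_F|\nabla\chi_r|\,dm\le C\delta/r=C/c_\eps$. As $\delta\to0$, we have
$\chi_r\to\chi$ in $L^1(F)$. By lower semicontinuity, the variation of $\chi$ in
the interior of $F$ is at most $C/c_\eps$. This bound does not depend on $F$.
\end{proof}

\subsection{The perimeter is zero}

We use De Giorgi's structure theorem and the locality of approximate tangent
spaces \cite[Thm.~3.59 and \S\S2.9--2.11]{afp}, in the following form. We have
$D\chi=\nu P$, where $\nu$ is a unit covector field. The measure $P$ is the
restriction of the Hausdorff measure $\mathcal H^{2d-2}$ to a subset of a countable
union of $C^1$ hypersurfaces. For any $C^1$ hypersurface $S\subset\mM$, we have
$\ker\nu(x)=T_xS$ at $P$-a.e.\ $x\in S$.

Since $\chi$ is invariant, $\nu(X)=0$ holds $P$-a.e. So there is a unique unit
vector $(J_x,J_x')\in v^\perp\times v^\perp$ such that
\[
 \nu(x)(dq,dv)=J_x\cdot dv-J_x'\cdot dq .
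\]
Let $(J_x(t),J_x'(t))$ be the Jacobi field with this initial value. The flow
preserves $X$ and the symplectic form, so this field represents the covector
$\nu(x)\circ(D\phi^t)^{-1}$ in the same way.

Now $\phi^t$ preserves both $m$ and $\chi$. We change variables in the identity
$\int D\chi(Y)=-\int\chi\operatorname{div}Y\,dm$, which holds for compactly
supported Lipschitz vector fields $Y$. This gives, for each $t$ and each Borel set
$A\subset\mM^t$,
\begin{equation}\label{transp}
 P(\phi^tA)=\int_A\bigl|(J_x(t),J_x'(t))\bigr|\,dP(x).
\end{equation}
It also shows that, for $P$-a.e.\ $x\in\mM^t$, the vector attached to $\phi^tx$ is
a positive multiple of $(J_x(t),J'_x(t))$.

The measure $P$ is singular with respect to $m$, so it might be carried by singular
trajectories. The next lemma shows that these can only be singular in the harmless
direction of time.

\begin{lemma}\label{lem-sing}
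For $P$-a.e.\ $x$ whose forward trajectory is singular, $J_x\cdot J_x'<0$.
\end{lemma}

\begin{proof}
Follow the trajectory up to a rational time in its last flight. By \eqref{transp}
and the monotonicity of $J\cdot J'$, it is enough to consider the points $x=(q,v)$
whose \emph{first} hit is singular.

We will use the following observation. Suppose that $\nu(x)$ is proportional to the
covector
\begin{equation}\label{cov}
 (dq,dv)\mapsto\alpha\cdot(dq+t\,dv),\qquad
 \text{where }0\ne\alpha\in v^\perp\text{ and }t>0 .
\end{equation}
Then $(J_x,J_x')$ is proportional to $(t\alpha,-\alpha)$, and so $J_x\cdot J_x'<0$.

\medskip\noindent
\emph{Tangential hits.} All hits outside $E$ are described by countably many of the
functions $f$ in (H1), namely those attached to the rational points of $Q$. An
affine $f$ admits no tangential hit. For a strictly convex $f$, consider the open
set of $x$ for which $t\mapsto f(q+tv)$ has a critical point $t(x)>0$. This point
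is unique and is a $C^1$ function of $x$. The differential of
$\hat f(x):=f(q+t(x)v)$ has the form \eqref{cov}, with $\alpha=\nabla f(q+t(x)v)$.
So $\{\hat f=0\}$ is a $C^1$ hypersurface. It contains the points under
consideration, and at $P$-a.e.\ point of it $\nu$ is proportional to $d\hat f$.

\medskip\noindent
\emph{Hits at an edge.} Let $S$ be one of the hypersurfaces that carry $P$. Let
$S_0$ be the set of $x\in S$ at which $\ker\nu=T_xS$, $\nu(X)=0$ and
$J_x\cdot J_x'\ge0$. Consider the map
\[
 \Gamma:S\times(0,\infty)\to\R^d,\qquad\Gamma(x,t):=q+tv .
\]
It is a submersion at each point of $S_0\times(0,\infty)$. Otherwise some
$\alpha\ne0$ would be orthogonal to the range of $D\Gamma$. Then $\alpha\perp v$,
and the covector \eqref{cov} would vanish on $T_xS$. It would be proportional to
$\nu(x)$, contradicting $x\in S_0$.

Near each point of $S_0\times(0,\infty)$, the set $\Gamma^{-1}(E)$ is therefore
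$C^1$-diffeomorphic to a subset of $E\times\R^{d-1}$. By (H2), each bounded part of
$E$ can be covered by $O(r^{2-d})$ balls of radius $r$. So $E\times\R^{d-1}$ has
Hausdorff dimension at most $2d-3$. Projecting to $S$, we see that the points of
$S_0$ whose ray meets $E$ form an $\mathcal H^{2d-2}$-null set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-rig}]
Let $A:=\{x\in\mM(a,1):J_x\cdot J_x'\ge0\}$. By Lemma \ref{lem-sing}, $P$-a.e.\
$x\in A$ has a regular forward trajectory. For such $x$ we have $J_x(t)\ne0$ for
all $t>0$. So \eqref{grow} gives a measurable function $\kappa(x)>0$ such that
$|J_x(t)|\ge\kappa(x)e^{\lambda t}$ for $t\ge1$.

Take $\eps:=1/8K$ and $k\in\Z^+$. By (H3), there are at most $2K$ collisions in the
time interval $[k-\eps,k+1+\eps]$. Hence the trajectory spends at least half of
$[k,k+1]$ in $\mM_\eps$. By \eqref{transp} and Lemma \ref{lem-bv},
\begin{align*}
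 \frac{e^{\lambda k}}2\int_A\kappa\,dP
 &\le\int_k^{k+1}\!\!\int_{A\cap\phi^{-t}\mM_\eps}|J_x(t)|\,dP(x)\,dt\\
 &\le P\bigl(\mM_\eps\cap\mM(a,k+2)\bigr)\le Ck^d .
\end{align*}
Letting $k\to\infty$, we get $P(A)=0$. As $a$ is arbitrary,
$P\{J_x\cdot J_x'\ge0\}=0$.

The same argument in reverse time gives $P\{J_x\cdot J_x'\le0\}=0$. So $D\chi=0$,
and $\chi$ is a.e.\ constant on each connected component of $\mM$.
\end{proof}

\subsection{Limits of tables}

\begin{proof}[Proof of Proposition \ref{prop-cpt}]
Let $(Q_n,E_n)\in\mX$. The functions $s_n,\rho_n$ are uniformly bounded and
$1$-Lipschitz. So a subsequence converges locally uniformly to a pair $(s,\rho)$.
This is the pair attached to the table $Q:=\{s>0\}$, $E:=\{\rho=0\}$, which lies in
the same cylinder. It satisfies (H2) by Fatou's lemma.

We check (H1). Let $q\in Q$. For large $n$ we have $q\in Q_n$; let $f_n$ be the
function given by (H1) at $q$. A subsequence converges in $C^2_{\rm loc}$, on
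$\mB(q,\rho(q)/K)$, to a function $f$ with the same bounds and the same alternative
between affine and convex. There remain three conditions.
\begin{itemize}
\item If $f(y)>0$, then $f_n>0$ on a fixed ball about $y$, for large $n$. So
$y\in Q$.
\item If $f(y)=0$, then $y$ is a limit of zeros of $f_n$, because
$\nabla f(y)\ne0$. So $s(y)=0$.
\item The $f_n$ are positive at $q$ and have no zeros in a fixed ball about $q$.
So $f\ge0$ near $q$. Since $\nabla f(q)\ne0$, this gives $f(q)>0$.
\end{itemize}

Next, take a regular segment in $Q$ starting at $x$, and let $x_n\to x$. Compact
parts of its flights lie in $Q_n$ for large $n$. At each collision, apply the
preceding paragraph at a point of the incoming flight close to the wall. The
collision is transversal and does not lie in $E$. So the trajectory of $x_n$ in
$Q_n$ has a regular collision nearby, by the implicit function theorem. Its time,
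position, angle and second fundamental form converge to those of the given
collision. This proves the continuity of $q_t$. It also shows that both parts of
(H3) pass to the limit. Hence $\mX$ is compact.

Finally, let $Q_n\to Q$ in $\mX$ and $r>0$. The contributions of $\{s\ge r\}$ to
$\Delta_T(Q_n)$ converge to its contribution to $\Delta_T(Q)$, by dominated
convergence. For large $n$, the rest of $Q_n$ in the slab lies in
$\{0<s_n\le2r\}$. By \eqref{vol2} it contributes at most $CTr$, and the same is true
for $Q$. Letting $r\to0$, we get $\Delta_T(Q_n)\to\Delta_T(Q)$.
\end{proof}

\appendix
\section{Appendix: The earlier hypotheses, and an example}

In \cite{sldc}, the boundary of the table is a locally finite union of compact,
uniformly $C^3$ pieces of hypersurfaces, which meet only along their borders. We
take `uniformly $C^3$' to mean that, near each of its points, a piece lies in a
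graph over a disc of fixed radius, with a fixed bound on the $C^3$ norm. Each piece
is either flat or dispersing, with second fundamental form between two positive
constants. Let $E$ be the union of the borders. Condition (H3), with $K$ large,
restates (A4).

\begin{proposition}\label{prop-app}
Let a table as just described have at most $K_3$ collisions in every time interval
of length $L$. Then it satisfies \emph{(H1)} for all large $K$, depending only on
the constants above. No algebraicity is needed.
\end{proposition}

\begin{proof}
Otherwise there are such tables, and points $q_j$ at which (H1) fails with
$K=K_j\to\infty$. Move $q_j$ to the origin and dilate by $K_j/\rho(q_j)$. The ball
in (H1) becomes the unit ball, the edges recede to infinity, and the curvatures
tend to zero.

On balls whose radii tend slowly to infinity, the sheets of the boundary are then
borderless and $C^1$-close to hyperplanes. They are disjoint, so they are nearly
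parallel. Suppose that the two sheets adjacent to the origin both meet $\mB(0,2)$.
A trajectory shot perpendicularly between them makes more than $K_3$ nearly normal
collisions in a bounded time. In the original units this time tends to zero, which
is impossible.

So at most one adjacent sheet meets $\mB(0,2)$. Let $\tilde s$ be the signed
distance from it, in the original units. Then (H1) holds for large $j$, with
$f=\tilde s$ if the sheet is flat and $f=e^{\tilde s}-1$ if it is dispersing. If
there is no such sheet, a positive affine function will do. This is a
contradiction.
\end{proof}

Thus every realization of the ensembles of \cite{sldc} is admissible, provided its
edges obey (H2). This uniformity of the edges is not listed separately there, and we
do not claim that it follows formally from (A6). It holds whenever the edges in each
cell are covered by boundedly many uniformly Lipschitz images of a $(d-2)$-cube. It
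also holds when the cells are drawn from a finite list of semi-algebraic shapes.

\medskip

We end with non-algebraic, non-random examples in every dimension. Start from a
$\Z^d$-periodic family of disjoint closed balls such that every line meets the
interior of one of them. Such families exist for all $d$ \cite{hz}, and explicit
ones for $d=3,4$ are given in \cite{nt}. Add a locally finite family of balls of
radius less than $1/2$, periodic along the first axis, whose interiors cover the
boundary of a wide cylinder. By Sard's theorem, we can enlarge the radii slightly,
periodically along the axis, so that the spheres through any point have linearly
independent normals.

Now perturb each sphere by a sufficiently small amount in the $C^3$ norm, with no
relation between the perturbations of different spheres. Let $Q$ be the part of the
cylinder outside all the resulting bodies, and let $E$ be the union of the pairwise
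intersections of their boundaries.

The intersections remain uniformly transversal, which gives (H2). Transversality
also bounds the number of collisions per unit time, by the theorem of Burago,
Ferleger and Kononenko on non-degenerate semi-dispersing billiards \cite{bfk}. By
compactness, every sufficiently long straight segment enters one of the original
balls to a definite depth. This property survives the perturbation, so the rest of
(H3) follows as in the proof of Theorem \ref{thm-sinai}. Finally, Proposition
\ref{prop-app} gives (H1). Every tube obtained in this way is therefore recurrent,
and ergodic on each of its connected components.

\end{document}
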